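\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Sharp regularity near $p=1$]{Sharp regularity and the pointwise mean value property for $p$-harmonic functions near $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$p$-Laplacian, mean value property, optimal regularity, minimal cones.}

\begin{abstract}\noindent
We determine, in every dimension $d$, the limit as $p\to1$ of the optimal regularity exponent of $p$-harmonic functions. For $d\ge8$ the limit is
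$$
\tfrac12\big(d-1-\sqrt{d^2-10d+17}\big)\in(2,3],
$$
and for $d\le7$ it is infinite. Hence, in every dimension, $p$-harmonic functions with $p$ close to $1$ are of class $C^{2,\alpha}$ and satisfy the asymptotic mean value property at every point. We also bound the dimension of the set of critical points of low vanishing order by $d-8+o(1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A harmonic function equals its average over balls. For $p$-harmonic functions, the weak solutions of
$$
\Delta_pu=\Div(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
$$
Manfredi, Parviainen and Rossi \cite{MPR} found the substitute
\begin{equation}\label{eq:mvp}
u(x)=\frac{p-2}{2(p+d)}\Big(\max_{\overline B_r(x)}u+\min_{\overline B_r(x)}u\Big)+\frac{2+d}{p+d}\fint_{B_r(x)}u\,dy+o(r^2),
\end{equation}
and del Teso and Lindgren \cite{dTL} found a variational counterpart. Both formulas are understood in the viscosity sense. Where $\nabla u\ne0$, a Taylor expansion shows that they also hold pointwise. At a critical point the classical theory only gives $u\in C^{1,\alpha}$ for some unspecified $\alpha$. The underlying question is therefore how fast the gradient has to vanish there. For $p<2$ it is conjectured that $u\in C^2$ in every dimension, see \cite[Conjecture 1.1(a)]{BDN}.

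In this paper we prove the conjecture for $p$ close to $1$, in every dimension, and we find the exact limit of the optimal exponent as $p\to1$. The equation loses its ellipticity in this limit, but the level sets of $u$ become area minimizing. We show that the critical points are then governed by the singularities of minimal hypersurfaces, and that the least regular solutions are modelled on Simons' cone and its relatives.

\section{Main results}
Our results are expressed through the exponent
$$
\gamma_d=\frac{d-3}{2}-\sqrt{\frac{(d-3)^2}{4}-(d-2)}\quad\text{for }d\ge8,\qquad \gamma_d=\infty\quad\text{for }2\le d\le7 .
$$
Thus $\gamma_8=2$, $\gamma_9=3-\sqrt2$, and $\gamma_d>1$ for all $d$. We write $C^{1+\gamma}$ for $C^{k,\alpha}$, where $k+\alpha=1+\gamma$ and $0<\alpha\le1$. If $u$ is $p$-harmonic in $\Omega$, we set
$$
\rho(x)=\sup\big\{r>0:\ B_r(x)\subset\Omega,\ \ \partial_eu>\tfrac12|\nabla u|\text{ in }B_r(x)\text{ for some unit vector }e\big\},
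$$
with $\sup\emptyset=0$. This function is $1$-Lipschitz and vanishes exactly at the critical points.

The first result is the regularity estimate. It is proved in Section \ref{sec:main}.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<\gamma<\gamma_d$. There are $p_0>1$ and $C$, depending only on $d$ and $\gamma$, such that the following holds for $1<p<p_0$.
\begin{enumerate}
\item[i)] If $u$ is $p$-harmonic in $B_1\subset\R^d$, then
$$
|\nabla u(x)|\le C\rho(x)^\gamma\sup_{B_1}|\nabla u|\qquad\text{for }x\in B_{1/2}.
$$
In particular, the gradient vanishes at least to order $\gamma$ at every critical point.
\item[ii)] Every $p$-harmonic function is locally of class $C^{1+\gamma}$, and
$$\|u\|_{C^{1+\gamma}(B_{1/4})}\le C(d,p,\gamma)\|u\|_{L^\infty(B_2)}.$$
\item[iii)] If $u$ is $p$-harmonic in $\R^d$ and $\sup_{B_R}|\nabla u|=o(R^\gamma)$ as $R\to\infty$, then $u$ is affine.
\end{enumerate}
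\end{theorem}

Since $\gamma_d>1$, this has the following consequence.

\begin{corollary}\label{cor:mvp}
For every $d\ge2$ there is $p_0>1$ such that, for $1<p<p_0$, all $p$-harmonic functions in open subsets of $\R^d$ are of class $C^2$ and satisfy \eqref{eq:mvp} at every point.
\end{corollary}

The second result, proved in Section \ref{sec:sharp}, shows that $\gamma_d$ is optimal.

\begin{theorem}\label{thm:sharp}
Let $d\ge8$. For every $p$ close enough to $1$ there is a $p$-harmonic function in $\R^d$ which is homogeneous of some degree $1+\gamma_{d,p}$ and is not of class $C^{1+\gamma}$ near the origin for any $\gamma>\gamma_{d,p}$. Moreover, $\gamma_{d,p}\to\gamma_d$ as $p\to1$.
\end{theorem}

The last result says that such behavior is confined to a small set. Its proof is in Section \ref{sec:dim}.

\begin{theorem}\label{thm:dim}
Let $d\ge8$, $K>0$ and $s>d-8$. There is $p_0=p_0(d,K,s)>1$ such that, if $1<p<p_0$ and $u$ is $p$-harmonic, then
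$$
|\nabla u(y)|=O(|y-x|^K)\quad\text{as }y\to x
$$
at $\mathcal H^s$-almost every critical point $x$ of $u$.
\end{theorem}

The number $d-8$ cannot be lowered, as one sees by adding dummy variables to the example in $\R^8$ from Theorem \ref{thm:sharp}.

\section{Related results}
The $C^{1,\alpha}$ regularity of $p$-harmonic functions for all $p>1$ goes back to \cite{DiB,Lew}. In the plane, the optimal exponent was found in \cite{IM}. The planar theory was used to prove \eqref{eq:mvp} pointwise in \cite{LM,AL}, and the variational formula pointwise for $p>1.117\ldots$ in \cite{dTL}.

For $d\ge3$, Arroyo, Calder and Parviainen \cite{ACP} showed that \eqref{eq:mvp} can fail pointwise when $p>2$. Lee and Oh \cite{LO} proved the $C^{p'}$ conjecture, which also concerns $p>2$. For $p<2$, the closest work is that of Behn, Diening and Nowak \cite{BDN}. They obtain $C^2$ regularity for $d=3$, $p\ge4/3$, and for $d=4$, $p\ge200/101$. We know of no published $C^2$ result for $p$ near $1$ and $d\ge3$.

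Several ingredients of our proof are borrowed. The convergence of $p$-harmonic functions to functions of least gradient was studied in \cite{Juu}. The exponent $\gamma_d$ comes from Simons' inequality \cite{Simons}. Its role in the decay of positive Jacobi fields is due to Simon \cite{Sim08}, and Lemma \ref{lem:decay} is a version of his result. The threshold $1$ appears in the Bernstein theorem of Ecker and Huisken \cite{EH}. Our two-point arguments follow the method of Ishii and Lions \cite{IL}, and a different two-point function is used in \cite{LO}. The barrier in Section \ref{sec:sharp} is close to the sub-calibrations of \cite{DP}.

\section{Comments on our results}
\subsection*{Comments on the exponent}
The quantity $1/|\nabla u|$ measures the distance between neighboring level sets. For $p=1$ it is formally a positive Jacobi field. On a singular minimizing cone such fields decay at least like $|x|^{-\gamma_d}$, so $|\nabla u|$ should grow at least like $|x|^{\gamma_d}$.

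\subsection*{Comments on the proof}
The main difficulty is to rule out critical points near a \emph{flat} level set. Next to such a level set, $|\nabla u|$ may be as small as $e^{-c/(p-1)}$, and where this happens the level sets are not close to minimal. The limit of $|\nabla u|^{p-2}\nabla u$ is a calibration, but for $d\ge4$ a calibration of a hyperplane need not be constant \cite{LS}. Section \ref{sec:flat} deals with these points.

\subsection*{What remains open}
We do not settle the $C^2$ conjecture in the whole range $1<p<2$. Our $p_0$ comes from compactness. It is not explicit and it depends on $d$.

\subsection*{Plan of the paper}
Section \ref{sec:not} collects notation and known facts. Section \ref{sec:limit} describes the limit $p\to1$, and Section \ref{sec:flat} treats flat limits. The three theorems are proved in Sections \ref{sec:main}--\ref{sec:sharp}. The Appendix contains three auxiliary estimates for a single solution.

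\section{Notation and prerequisites}\label{sec:not}
We assume $1<p<2$ and write $x=(x_1,x')$. For a $p$-harmonic function $u$ we put
$$
\theta=p-1,\qquad w=|\nabla u|,\qquad \nu=\frac{\nabla u}{w},\qquad \sigma=w^\theta\nu,\qquad a=I-(1-\theta)\,\nu\otimes\nu ,
$$
with $\sigma=0$ at critical points. The field $\sigma$ is continuous and divergence free. A \emph{rescaling} of $u$ is a function $u(x_0+rx)/r$. Its field is $\sigma(x_0+rx)$. If $\chi$ is a nondecreasing Lipschitz function of $u$, then
\begin{equation}\label{eq:flux}
\int\phi\,|\sigma||\nabla\chi|=-\int\chi\,\sigma\cdot\nabla\phi\qquad\text{for }\phi\in C^1_c .
\end{equation}
Where $w>0$, the function $u$ is smooth. With $L=\sum a_{ij}\partial_{ij}$ and $b=(I-\nu\otimes\nu)\nabla\log w$, the equation and its derivatives read
\begin{equation}\label{eq:L}
Lu=0,\qquad L(\partial_ku)=2(1-\theta)\,b\cdot\nabla\partial_ku .
\end{equation}
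We write $\langle\xi,\eta\rangle_a=a\xi\cdot\eta$ and $|\xi|_a^2=a\xi\cdot\xi$. For gradients of vector fields we sum over the components.

A \emph{minimal set} is a local minimizer of perimeter. We take its open representative $E$, for which $\partial E$ is the support of $|D1_E|$, and we denote the second fundamental form by $A$. We use the following facts. For (M1) and (M2), see \cite{Giu}.
\begin{enumerate}
\item[(M1)] Minimal sets are compact in $L^1_{\rm loc}$. Their boundaries converge locally in the Hausdorff sense, and smoothly near regular points of the limit. The singular set has dimension at most $d-8$. A boundary point is regular if a tangent cone there is a half-space, or if the set is a Lipschitz epigraph near it.
\item[(M2)] There is $\delta_0=\delta_0(d)\in(0,1/3)$ such that a minimal set $E\ne\emptyset,\R^d$ in $\R^d$ is a half-space in each of these cases: $d\le7$; $E$ or its complement lies in a half-space; a tangent cone at infinity has its boundary in $\{|x_1|\le\delta_0|x'|\}$, up to a rotation.
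\item[(M3)] The regular part of the boundary of a minimal set in $\R^d$ is connected \cite{BG}.
\item[(M4)] Let $\Gamma$ be the regular part of the link of a minimal cone which is not a half-space, and let $\mu<d-2$. Then the first Dirichlet eigenvalue of $-\Delta_\Gamma-|A|^2$ is less than $-\mu$ on some smooth domain compactly contained in $\Gamma$ \cite{Simons,Zhu}.
\item[(M5)] Two minimizing boundaries with disjoint regular parts are disjoint \cite{Sim87}. The union of the singular sets of any family of pairwise disjoint minimizing boundaries in an open set has dimension at most $d-8$ \cite{CMS}.
\end{enumerate}

\section{The limit $p\to1$}\label{sec:limit}
\begin{definition}
A sequence $(u_j)$ is \emph{admissible} in $\Omega$ if $\theta_j=p_j-1\to0$ and, for every open $U\Subset\Omega$, the function $u_j$ is $p_j$-harmonic in $U$ for large $j$,
$$
\limsup_j\,\sup_U|\sigma_j|\le1,\qquad\text{and}\qquad\sigma_j\rightharpoonup\sigma\ \text{ weakly* in }L^\infty(U).
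$$
A point $x$ is \emph{strong} if, along a subsequence, there are $x_j\to x$ with $|\sigma_j(x_j)|\to1$.
\end{definition}

In this setting $\sigma$ denotes the limit field. It satisfies $|\sigma|\le1$ and $\Div\sigma=0$. By mollification, every set $E$ of locally finite perimeter satisfies
\begin{equation}\label{eq:cal}
\int\phi\,d|D1_E|\ge-\int_E\sigma\cdot\nabla\phi\qquad\text{for }0\le\phi\in C^1_c(\Omega).
\end{equation}
We call $E$ \emph{calibrated} if equality always holds. Calibrated sets are minimal: take $\phi=1$ where a competitor differs from $E$. By submodularity of the perimeter, the union and the intersection of two calibrated sets are calibrated. By lower semicontinuity, being calibrated is preserved when the sets converge in $L^1_{\rm loc}$ and the fields converge weakly*. Finally, a set and its complement cannot both be calibrated near a boundary point.

\begin{lemma}\label{lem:cross}
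Let $E$ and $E'$ be calibrated.
\begin{enumerate}
\item[(a)] If $x\in\partial E\cap\partial E'$ is a regular point of $\partial E$, then $E=E'$ near $x$.
\item[(b)] If $\Omega=\R^d$ and $E=\{x_1>0\}$, then $E'$ is $\emptyset$, $\R^d$ or a translate of $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose $x\in\partial(E\cap E')$. The tangent cones of $E\cap E'$ at $x$ lie in a half-space, so $x$ is a regular point. The strong maximum principle for minimal graphs gives $E\cap E'=E$ near $x$. Thus, near $x$, the set $E\cap E'$ is $E$ or empty. Likewise $E\cup E'$ is $E$ or everything. Since $x\in\partial E'$, the set $E'$ is locally $E$ or its complement, and the complement is not calibrated.

(b) Applying (M2) to $E\cap E'$ and $E\cup E'$, we find $E'=\{\alpha<x_1<0\}\cup\{x_1>\beta\}$ with $-\infty\le\alpha\le0\le\beta\le\infty$. By (a), either $\alpha=0$ or $\beta=0$.
\end{proof}

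\begin{lemma}\label{lem:level}
Let $(u_j)$ be admissible, $t_j\in\R$ and $h_j>0$ with $h_j^{\theta_j}\to1$. Along a subsequence, there are levels $s_j\in[t_j+\frac13h_j,t_j+\frac23h_j]$ such that $\{u_j>s_j\}$ converges in $L^1_{\rm loc}$ to a calibrated set $E$. For large $j$,
\begin{equation}\label{eq:sides}
\begin{aligned}
u_j&\ge s_j-2^{-1/\theta_j}&&\text{on any given compact subset of }E,\\
u_j&\le s_j+2^{-1/\theta_j}&&\text{on any given compact subset of }\Omega\setminus\overline E .
\end{aligned}
\end{equation}
In particular, let $x_j\to x\in\Omega$. If $u_j(x_j)\ge t_j+h_j$, then $x\in\overline E$. If $u_j(x_j)\le t_j$, then $x\notin E$.
\end{lemma}
\begin{proof}
Let $\chi_j=\min\{1,(3(u_j-t_j)/h_j-1)_+\}$. Where $w_j\le\theta_jh_j$ we have $|\nabla\chi_j|\le3\theta_j$. Elsewhere $|\sigma_j|\ge(\theta_jh_j)^{\theta_j}\to1$. By \eqref{eq:flux}, for $\phi\ge0$,
$$
\int\phi|\nabla\chi_j|\le-(1+o(1))\int\chi_j\sigma_j\cdot\nabla\phi+o(1).
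$$
So a subsequence converges in $L^1_{\rm loc}$ to some $\chi\in BV_{\rm loc}$ with $\int\phi\,d|D\chi|\le-\int\chi\,\sigma\cdot\nabla\phi$. By the coarea formula and \eqref{eq:cal}, the set $E=\{\chi>s\}$ is calibrated for almost every $s\in(0,1)$. We choose such an $s$ with $|\{\chi=s\}|=0$, so that $\{\chi_j>s\}\to E$. Now \eqref{eq:sides} follows from Lemma \ref{lem:dg}, applied to $\pm u_j$ in small balls. The last claim holds since $h_j/3>2^{-1/\theta_j}$ for large $j$.
\end{proof}

\begin{lemma}\label{lem:strong}
A point $x$ is strong if and only if it lies on the boundary of a calibrated set. If $x$ is strong, such a set is produced by Lemma \ref{lem:level}.
\end{lemma}
\begin{proof}
If $x$ is not strong, then $|\sigma|\le m<1$ near $x$. Applying \eqref{eq:cal} to $\sigma/m$, we see that calibrated sets have no perimeter near $x$. Conversely, let $|\sigma_j(x_j)|\to1$ with $x_j\to x$. Let $t_j$ be the minimum and $h_j$ the oscillation of $u_j$ on $\overline B_{\theta_j}(x_j)$. By Lemma \ref{lem:grad}, $h_j\ge c\,\theta_j^{3/2}w_j(x_j)$. Hence $h_j^{\theta_j}\to1$, and Lemma \ref{lem:level} gives $x\in\overline E\setminus E$.
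\end{proof}

\section{Flat limits}\label{sec:flat}
We call $(u_j)$ \emph{flat} if it is admissible in $\R^d$ and $H=\{x_1>0\}$ is calibrated. Flatness is preserved by passing to $u_j(Rx)/R$ with $R$ fixed, or to $-u_j(-x)$. The aim of this section is the following result.

\begin{proposition}\label{prop:flat}
If $(u_j)$ is flat, then $\sigma_j\to e_1$ locally uniformly in $\R^d$.
\end{proposition}

We often drop the index $j$. For a pair $(x,y)$ we write $\ell=|y'-x'|$ and $e=(0,y'-x')/\ell$. The component of a vector $\zeta$ orthogonal to $e_1$ and $e$ is denoted by $\zeta^\perp$.

\subsection{Almost monotonicity}
\begin{lemma}\label{lem:mono}
Let $(u_j)$ be flat, $h_j^{\theta_j}\to1$ and $0<\delta\le\delta_0$. For large $j$, we have $u_j(x)-u_j(y)<h_j$ whenever $x\in B_2$, $|y-x|\le1$ and $y_1-x_1\ge\theta_j^6+\delta\ell$.
\end{lemma}
\begin{proof}
Suppose that, along a subsequence, this fails at pairs $(\bar x,\bar y)$ depending on $j$. For $x,y\in\overline B_1(\bar x)$ put
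$$
G(x,y)=y_1-x_1-\omega(\ell)-|x-\bar x|^2,\qquad\omega(\ell)=\delta\big(\ell-\tfrac16\ell^{3/2}\big).
$$
Note that $\delta/2\le\omega'\le\delta$. Let $g(\lambda)$ be the maximum of $G$ over the pairs with $u(x)-u(y)\ge\lambda$.

\textit{Step 1: Choice of a pair.} We have $\theta^6\le g(\lambda)\le2$ for $0<\lambda\le h$. Considering the values $g(3^{-i}h)$, we find $\lambda\in[\theta^{12}h,h]$ with $g(\lambda/3)\le2g(\lambda)$. Let $(x,y)$ realize $g(\lambda)$, and let $D=y_1-x_1$. Then
$$
\theta^6\le g(\lambda)\le D,\qquad\ell\le2D/\delta,\qquad|x-\bar x|^2\le D .
$$
We apply Lemma \ref{lem:level} to the interval $[u(y),u(y)+\lambda]$. By Lemma \ref{lem:cross}(b), the resulting set is a translate of $H$. Hence $D\to0$. In particular, $(x,y)$ is an interior point of the domain of $G$.

\textit{Step 2: We have $\ell\ge D$ for large $j$.} Pass to a subsequence such that the rescalings $u(x+DZ)/D$ are admissible in $\R^d$ and $(y-x)/D\to Y$. Then $Y_1=1$. We apply Lemma \ref{lem:level} to these rescalings and the interval
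$$\big[D^{-1}(u(y)+\lambda/3),\ D^{-1}(u(y)+2\lambda/3)\big].$$
This gives a minimal set $E$ in $\R^d$ with $0\in\overline E$ and $Y\notin E$.

If $Z_1>3+\delta|Z'|$, then $G(x,x+DZ)>2D\ge g(\lambda/3)$. Hence $u(x+DZ)>u(x)-\lambda/3\ge u(y)+2\lambda/3$, and so $Z\in\overline E$. Similarly, if $Y_1-Z_1>4+\delta|Y'-Z'|$, then $G(x+DZ,y)>2D$ for large $j$. Hence $u(x+DZ)<u(y)+\lambda/3$, and so $Z\notin E$. By (M2), $E$ is a half-space, which must be of the form $\{Z_1>c+v\cdot Z'\}$ with $|v|\le\delta$. From $0\in\overline E$ and $Y\notin E$ we get $1\le v\cdot Y'$. Thus $|Y'|\ge1/\delta>1$.

\textit{Step 3: The second order condition.} We use Lemma \ref{lem:two}. Here $n_y=e_1-\omega'e$, $|n_x-n_y|=2|x-\bar x|\le2\sqrt\ell$, and
$$
Q(\xi,\eta)=\frac{\delta}{8\sqrt\ell}\big((\eta-\xi)\cdot e\big)^2-\frac{\omega'}{\ell}|(\eta-\xi)^\perp|^2-2|\xi|^2 .
$$
Choose bases with $\eta_1$ parallel to $e+\omega'e_1$ and $|\xi_i-\eta_i|\le C\sqrt\ell$, and then replace $\eta_1$ by $-\eta_1$. Now $|(\eta_i-\xi_i)^\perp|\le C\sqrt\ell$ for all $i$, while $|(\eta_1-\xi_1)\cdot e|\ge1$. Thus \eqref{eq:two} gives $\delta/(8\sqrt\ell)\le C$. This is impossible, since $\ell\to0$.
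\end{proof}

Next we pass from differences to derivatives.

\begin{lemma}\label{lem:cone}
Let $(u_j)$ be flat, $h_j^{\theta_j}\to1$ and $\delta,R>0$. For large $j$,
$$|\nabla'u_j|\le\delta(\partial_1u_j+h_j)\quad\text{in }B_R .$$
\end{lemma}
\begin{proof}
We may assume $R=1$ and $\delta\le\delta_0$. Let $T=\theta^5$ and $k=2h/T$. It suffices to prove $|\nabla'u|\le3\delta\,\partial_1u+2k$, since we can afterwards rename $\delta$ and $h$.

Let $f$ be smooth and $0$-homogeneous on $\R^d\setminus\{0\}$ with $0\le f\le1$, such that $f=0$ for $z_1\ge3\delta|z'|$ and $f=1$ for $z_1\le2\delta|z'|$. Fix $\bar x\in B_1$ and put
$$
\varphi(x,z)=k\exp\Big(\frac{|x-\bar x|^2+f(z)}{\theta}\Big)\Big(|z|-\frac{|z|^2}{4T}\Big),\qquad |x-\bar x|\le1,\quad|z|\le T .
$$
We claim that $u(x)-u(x+z)\le\varphi(x,z)$ for large $j$. The lemma then follows by taking $x=\bar x$ and $z=t(3\delta,v)$ with $|v|=1$ and $t\downarrow0$.

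The claim holds if $|x-\bar x|=1$ or $f(z)=1$, because $\frac34ke^{1/\theta}\ge\sup_{B_3}w$ for large $j$. It holds if $|z|=T$ and $f(z)<1$, by Lemma \ref{lem:mono}. So if it fails, then $u(x)-u(x+z)-\varphi$ has an interior maximum with $z\ne0$. With $y=x+z$ and $\hat z=z/|z|$, at this point
$$
|\nabla u(y)|\ge\hat z\cdot\nabla_z\varphi\ge\frac{\varphi}{2|z|},\qquad|\nabla u(x)-\nabla u(y)|=|\nabla_x\varphi|\le\frac{2\varphi}{\theta}.
$$
Thus neither point is critical, and $|\nu(x)-\nu(y)|\le C|z|/\theta$. The matrices $S=a^{1/2}=I-(1-\sqrt\theta)\nu\otimes\nu$ satisfy the same bound $|S(x)-S(y)|\le C|z|/\theta$.

Take an orthonormal basis $(g_i)$ with $S(y)g_1=\kappa\hat z$, where $\sqrt\theta\le\kappa\le1$. Put $\xi_i=S(x)g_i$, $\eta_1=-S(y)g_1$ and $\eta_i=S(y)g_i$ for $i\ge2$. We add the second order conditions for the variations $(\xi_i,\eta_i)$ of $(x,y)$. The terms with $D^2u$ add up to $Lu(x)-Lu(y)=0$. Hence the second derivatives of $\varphi$ in the directions $(\xi_i,\eta_i-\xi_i)$ have a nonnegative sum. On the other hand, $\eta_1-\xi_1=-2\kappa\hat z+O(|z|/\theta)$ and $\eta_i-\xi_i=O(|z|/\theta)$ for $i\ge2$, while
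$$
\partial_{\hat z\hat z}\varphi\le-\frac{\varphi}{2T|z|},\qquad |z|^2|D^2_{zz}\varphi|+|z||D^2_{xz}\varphi|+|D^2_{xx}\varphi|\le\frac{C\varphi}{\theta^2}.
$$
The sum is therefore at most $(-2\theta^{-4}+C\theta^{-3})\varphi/|z|$, which is negative for large $j$.
\end{proof}

The error term can be made exponentially small.

\begin{lemma}\label{lem:m0}
There is $m_0=m_0(d)\in(\frac12,1)$ such that, for every flat sequence and every $R$,
\begin{equation}\label{eq:m0}
|\nabla'u_j|\le\partial_1u_j+m_0^{1/\theta_j}\quad\text{in }B_R\text{ for large }j .
\end{equation}
\end{lemma}
\begin{proof}
By rescaling we may take $R=1$. If the lemma is false, then for each $k\ge3$ some flat sequence violates \eqref{eq:m0} with $m_0=1-1/k$ for infinitely many $j$. Choose from it a violating term which is defined in $B_k$, has $\theta\le1/k$ and $|\sigma_j|\le1+1/k$ there, and whose field is within $1/k$ of the limit field in a fixed metric for local weak* convergence. The fields calibrating $H$ form a weak* closed set. So a subsequence of the chosen terms is flat. This contradicts Lemma \ref{lem:cone} with $\delta=1$ and $h=(1-1/k)^{1/\theta}$.
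\end{proof}

\subsection{The limit field is constant}
\begin{lemma}\label{lem:const}
If $(u_j)$ is flat, then $\sigma=e_1$, and $\sigma_j\to e_1$ in $L^2_{\rm loc}$.
\end{lemma}
\begin{proof}
The second claim follows from the first, since $\limsup|\sigma_j|\le1$. By Lemmas \ref{lem:strong} and \ref{lem:cross}(b), we may assume that \eqref{eq:sides} holds with $E=H$. Fix $m\in(m_0,1)$. Let $\cR$ be the set of subsequential limits of pairs in
$$
\cR_j=\{(x,y):u_j(x)-u_j(y)\ge m^{1/\theta_j}\}.
$$
By \eqref{eq:m0}, pairs in $\cR$ satisfy $y_1-x_1\le\ell$. By \eqref{eq:sides}, none of them has $x_1<0<y_1$.

\textit{Step 1: We have $y_1\le x_1$ on $\cR$.} Suppose not. By the symmetry $u\mapsto-u(-x)$, we may assume that some pair in $\cR$ has $y_1>x_1\ge0$. Let $\e=\e(d)>0$ be small. Let $\Lambda\in(0,1]$ be the supremum of
$$\frac{y_1-x_1}{\ell\,(1+x_1/\ell)^{\e}}$$
over all such pairs, and put
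$$
G(x,y)=y_1-\Phi(x_1,\ell),\qquad\Phi(s,\ell)=s+\Lambda\ell^{1-\e}(\ell+s)^\e .
$$
Take a maximizing sequence of pairs. Along it $x_1/\ell$ is bounded, because $y_1-x_1\le\ell$. We dilate and translate horizontally so that the pairs, now called $P_i$, have $x'=0$ and $\ell=1$. Along a subsequence, $G(P_i)\ge-i^{-2}$ and $P_i\to P=(x,y)$, where $G(P)=0$.

In a fixed small closed ball around $P$ we have $y_1>\max\{x_1,0\}$. So $G\le0$ on the part of each transformed copy of $\cR$ in this ball. For a suitable $j\ge i$, the maximum of $G-|\cdot-P_i|^2/i$ over the transformed copy of $\cR_j$ in the ball is then attained within distance $\sqrt{3/i}$ of $P_i$. We apply Lemma \ref{lem:two} there and let $i\to\infty$. This shows that \eqref{eq:two} holds for $G$ at $P$, with $\theta=0$.

At $P$ put $s=x_1$, $\tau=\Lambda(1+s)^\e=y_1-x_1\in(0,1]$ and $\beta=\e\tau/(1+s)$. Then $\Phi_\ell\in[\tau/2,\tau]$, $n_y=e_1-\Phi_\ell e$, $n_x=n_y+\beta e_1$, and
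$$
Q(\xi,\eta)=\e(1-\e)\,\tau\,\Big(\frac{s\,(\eta-\xi)\cdot e-\xi\cdot e_1}{1+s}\Big)^2-\Phi_\ell\,|(\eta-\xi)^\perp|^2 .
$$
Choose bases with $\eta_1$ a positive multiple of $e+\Phi_\ell e_1$ and $|\xi_i-\eta_i|\le C\beta$. Then $\xi_1\cdot e_1\ge\tau/4-C\e\tau$ and $s|\eta_1-\xi_1|\le C\e\tau$. Therefore
$$
\sum_{i<d}Q(\xi_i,\eta_i)\ge\frac{\tau^3}{(1+s)^2}\,(c\,\e-C\e^2),
$$
with $c,C>0$ depending only on $d$. This is positive for small $\e$, a contradiction.

\textit{Step 2: Every point is strong.} Otherwise $|\sigma_j|\le m$ in some ball $B_r(z)$ for large $j$, with some $m\in(m_0,1)$. We use Step 1 with this $m$. On compact subsets of the slab $\{|x_1-z_1|<r/2\}$, for large $j$,
$$
u_j(z-\tfrac r2e_1)-m^{1/\theta_j}<u_j<u_j(z+\tfrac r2e_1)+m^{1/\theta_j}.
$$
The two bounds differ by at most $(2+r)m^{1/\theta_j}$. By Lemma \ref{lem:grad}, $|\sigma|\le m$ in the whole slab. By symmetry we may assume that the slab contains $\{t_1<x_1<t_2\}$ with $0<t_1<t_2$. We use the equality in \eqref{eq:cal} for $H$ with $\phi=\phi_1(x_1)\phi_2(x'/R)$, where $\int\phi_2=1$, $\phi_1=1$ on $[0,t_1]$, and $\phi_1$ decreases to $0$ on $[t_1,t_2]$ and vanishes afterwards. This gives $R^{d-1}\le mR^{d-1}+CR^{d-2}$, which is false for large $R$.

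By Lemmas \ref{lem:strong} and \ref{lem:cross}(b), all the sets $\{x_1>t\}$ are thus calibrated. Integrating the equality in \eqref{eq:cal} over $t$ gives $\int\phi=\int\phi\,\sigma\cdot e_1$. Hence $\sigma=e_1$.
\end{proof}

\subsection{Uniform convergence}
\begin{proof}[Proof of Proposition \ref{prop:flat}]
By rescaling, it is enough to work in $B_{1/2}$. Let $v=(\partial_1u)_+^\theta$ and fix $k\in(m_0,1)$. We show that $v\ge k$ in $B_{1/2}$ for large $j$. Put
$$k_i=k+2^{-i-1}(1-k),\qquad r_i=\tfrac12+2^{-i-1},\qquad Y_i=|\{v<k_i\}\cap B_{r_i}|.$$
Let $g=\zeta(v)$, where $\zeta$ is smooth, equals $-1$ below $k_{i+1}$ and $0$ above $k_i$, and satisfies $0\le\zeta'\le C2^i$. Constants may depend on $k$ and $d$ but not on $j$.

The function $g$ is smooth, since it is constant near the critical set. For $\eta\in C_c^\infty(B_1)$ we expand the identity $\int\sigma_j\cdot\nabla\partial_1(g\eta)=0$ and integrate the term containing $\nabla\partial_1g$ by parts. This gives
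\begin{equation}\label{eq:cacc}
\int\eta\,\partial_1\sigma_j\cdot\nabla g=\int\partial_1g\;\sigma_j\cdot\nabla\eta+\int g\,\sigma_j\cdot\nabla\partial_1\eta .
\end{equation}
Where $\nabla g\ne0$, we have $w\le3\partial_1u$ by \eqref{eq:m0}. Since $\partial_1\sigma_j=w^{\theta-1}a\nabla\partial_1u$ and $a\ge\theta I$, at such points
$$
\partial_1\sigma_j\cdot\nabla g\ge\Big(\frac{w}{\partial_1u}\Big)^{\theta-1}\frac{|\nabla g|^2}{\zeta'}\ge c\,2^{-i}|\nabla g|^2 .
$$
Take $\eta=\phi^2$ in \eqref{eq:cacc}, with $\phi$ a cutoff between $B_{r_{i+1}}$ and $B_{r_i}$. As $|\sigma_j|\le2$, we get $\int\phi^2|\nabla g|^2\le C16^iY_i$. By the Sobolev inequality,
$$
Y_{i+1}^{1-1/d}\le C\int|\nabla(\phi g)|\le C4^iY_i .
$$
Hence $Y_i\to0$, provided $Y_0$ is smaller than a constant depending on $k$ and $d$. This holds for large $j$, because $v_j\to1$ in measure by Lemma \ref{lem:const}.

Thus $v_j\to1$ and $|\sigma_j|\to1$ uniformly in $B_{1/2}$. Finally, Lemma \ref{lem:cone} with $h_j=\inf_{B_{1/2}}\partial_1u_j$ shows that $\nu_j\to e_1$ uniformly there.
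\end{proof}

\begin{corollary}\label{cor:reg}
Let $(u_j)$ be admissible, let $E$ be calibrated, and let $x$ be a regular point of $\partial E$ with inner unit normal $N$. Then $\sigma_j(x_j)\to N$ whenever $x_j\to x$.
\end{corollary}
\begin{proof}
We may take $N=e_1$. Every weak* limit of $\sigma(x+\cdot/k)$, as $k\to\infty$, calibrates $H$. From any given subsequence we pick $j(k)\to\infty$ so fast that $|x_{j(k)}-x|\le1/k$ and the rescalings $k\,u_{j(k)}(x+\cdot/k)$ have a flat subsequence. Proposition \ref{prop:flat} applies to that subsequence.
\end{proof}

\section{The regularity estimate}\label{sec:main}
Let $\Sigma$ be a smooth minimal hypersurface. A lower semicontinuous function $W:\Sigma\to[0,\infty]$ is a \emph{Jacobi supersolution} if $\Delta_\Sigma\varphi+|A|^2\varphi\le0$ at every point where a smooth function $\varphi$ touches $W$ from below. Such a function is superharmonic. If $\Sigma$ is connected and $W\not\equiv\infty$, then $W\in L^1_{\rm loc}$ and the inequality holds in distributions.

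\subsection{The Jacobi inequality}
\begin{lemma}\label{lem:jac}
Let $(u_j)$ be admissible with $w_j$ locally uniformly bounded, and put
$$\overline w(x)=\limsup_{j\to\infty,\ y\to x}w_j(y).$$
If $\Sigma$ is the regular part of the boundary of a calibrated set $E$, then $1/\overline w$ is a Jacobi supersolution on $\Sigma$.
\end{lemma}
\begin{proof}
Let a smooth $\psi>0$ touch $\overline w|_\Sigma$ strictly from above at $x_0$. We must show that
\begin{equation}\label{eq:jac}
\frac{\Delta_\Sigma\psi}{\psi}\ge2|\nabla_\Sigma\log\psi|^2+|A|^2\quad\text{at }x_0 .
\end{equation}
Near $x_0$, let $s$ be the signed distance to $\Sigma$, positive in $E$, and let $N=\nabla s$. Extend $\psi$ to be constant along normals. For fixed $K>0$ and large $\Lambda$ put
$$
F_j=(1+K)w_j-K\nabla u_j\cdot N=w_j\big(1+\tfrac K2|\nu_j-N|^2\big),\qquad\Psi=\psi\,e^{\Lambda s^2}.
$$

\textit{Step 1: Choice of points.} By Corollary \ref{cor:reg}, the upper relaxed limit of $F_j$ equals $\overline w$ on $\Sigma$. Pass to a subsequence which realizes $\overline w(x_0)$, and maximize $F_j/\Psi$ over a small closed ball around $x_0$. The maxima are at least $1-o(1)$. So the maximum points accumulate, as $j\to\infty$, at a strong point $x_\Lambda$. By the usual penalization argument, $x_\Lambda\to x_0$ and $\Lambda s(x_\Lambda)^2\to0$ as $\Lambda\to\infty$.

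By Lemma \ref{lem:strong}, $x_\Lambda\in\partial E_\Lambda$ for a calibrated set $E_\Lambda$. Along a sequence $\Lambda\to\infty$ these sets converge, and the limit coincides with $E$ near $x_0$ by Lemma \ref{lem:cross}(a). So, near $x_0$, $\partial E_\Lambda$ is the normal graph over $\Sigma$ of a function which tends to zero smoothly. This function solves a linear elliptic equation. By Lemma \ref{lem:cross}(a), it vanishes identically or nowhere. Harnack's inequality and the gradient estimate show that the normal of $\partial E_\Lambda$ at $x_\Lambda$ differs from $N(x_\Lambda)$ by at most $C|s(x_\Lambda)|$.

We now apply Corollary \ref{cor:reg} to $E_\Lambda$ and take $j=j(\Lambda)$ large enough. We obtain interior maximum points of $F_j/\Psi$ which tend to $x_0$ and at which
\begin{equation}\label{eq:small}
\Lambda s^2\to0,\qquad\Lambda|\nu-N|^2\to0,\qquad\Lambda\theta\to0 .
\end{equation}

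\textit{Step 2: The computation.} All quantities are evaluated at these points. Since $\Sigma$ is minimal and $D^2s\,N=0$, we have $Ls=O(|s|+|\nu-N|^2)$. Also $|N|_a^2\le\theta+|\nu-N|^2$. So \eqref{eq:small} gives $|\nabla(\Lambda s^2)|_a\to0$ and $L(\Lambda s^2)\to0$. Hence
$$
\frac{LF}{F}\le\frac{L\Psi}{\Psi}\longrightarrow\frac{\Delta_\Sigma\psi}{\psi}(x_0).
$$
By \eqref{eq:L} and the chain rule,
\begin{align*}
\frac{LF}{w}={}&2(1-\theta)\,b\cdot\Big(\frac{\nabla F}{w}+KD^2s\,\nu\Big)-2K\langle\nabla\log w,D^2s\,\nu\rangle_a\\
&+(1+K)|D\nu|_a^2-2K\langle D\nu,DN\rangle_a-K\,\nu\cdot LN .
\end{align*}
Here $F/w\to1$, $D^2s\,\nu\to0$, $|DN|_a\to|A|$ and $\nu\cdot LN=-|DN|_a^2+o(1)$. Write $X=|D\nu|_a$. The first order condition $\nabla\log F=\nabla\log\Psi$ gives
$$|\nabla\log w-\nabla\log\psi|_a=o(1)(1+X).$$
In particular $b=\nabla_\Sigma\log\psi(x_0)+o(1)(1+X)$. Therefore
\begin{align*}
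\frac{LF}{w}&\ge2|\nabla_\Sigma\log\psi|^2+(1+K)X^2-2K|A|X+K|A|^2-o(1)(1+X)\\
&\ge2|\nabla_\Sigma\log\psi|^2+\frac{K}{1+K}|A|^2-o(1).
\end{align*}
Letting $\Lambda\to\infty$ and then $K\to\infty$ proves \eqref{eq:jac}.
\end{proof}

\subsection{Decay of supersolutions}
\begin{lemma}\label{lem:decay}
Let $d\ge8$ and $0<\gamma<\gamma_d$. Let $E\neq\emptyset,\R^d$ be a minimal set in $\R^d$ which is not a half-space. If $W$ is a Jacobi supersolution on the regular part of $\partial E$ and $W\ge c(1+|x|)^{-\gamma}$ with $c>0$, then $W\equiv\infty$.
\end{lemma}
\begin{proof}
Suppose $W\not\equiv\infty$. By (M3), $W$ is finite almost everywhere. Fix $\gamma<\gamma'<\gamma''<\gamma_d$.

For $x\in\partial E$, let $r_E(x)$ be the supremum of those $r$ for which $\partial E\cap B_r(x)$ is regular with $|A|\le1/r$. By (M1), it is continuous under convergence of the point and the set. By compactness, there is $\e_0>0$ such that every minimal cone $\mathcal C$ has a boundary point with $|x|=1$ and $r_{\mathcal C}(x)>\e_0$. Hence the closed set
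$$S_k=\{x\in\partial E:\ |x|\ge k,\ r_E(x)\ge\e_0|x|\}$$
has positive area for every $k\ge1$. Since $|x|^{\gamma'}W\to\infty$ at infinity, this function attains a finite minimum on $S_k$, at some point $x_k$.

Along a subsequence, $E/|x_k|$ converges to a minimal cone $\mathcal C$, which is not a half-space by (M2). Let $V$ be the lower relaxed limit of $W(|x_k|\,\cdot)/W(x_k)$ on the regular part of $\partial\mathcal C$. It is a Jacobi supersolution. It is finite at the regular point $\lim x_k/|x_k|$, and so it is locally integrable by (M3). By the choice of $x_k$,
\begin{equation}\label{eq:low}
V(x)\ge|x|^{-\gamma'}\qquad\text{if }|x|>1\text{ and }r_{\mathcal C}(x)>\e_0|x| .
\end{equation}

Put $\mu=\gamma''(d-3-\gamma'')<d-2$, and let $U$ be the domain given by (M4). By (M3), we can enlarge $U$ so that it is connected and meets $\{r_{\mathcal C}>\e_0\}$. Its positive first eigenfunction $\phi$, extended by zero, satisfies $\Delta_\Gamma\phi+|A|^2\phi\ge\mu\phi$. It follows that $f(r)=\int_UV(ry)\phi(y)\,dy$ satisfies
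$$
f''+\frac{d-2}{r}f'+\frac{\mu}{r^2}f\le0\quad\text{in distributions on }(0,\infty).
$$
This says that $r^{\gamma''}f$ is a concave function of $t=r^{-(d-3-2\gamma'')}\in(0,\infty)$. Being nonnegative, it is nondecreasing in $t$. Hence $f(r)\le Cr^{-\gamma''}$ for almost every $r\ge1$. But \eqref{eq:low} gives $f(r)\ge c\,r^{-\gamma'}$ for $r>1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of i)]
If i) fails, there are $p_j\to1$, $p_j$-harmonic functions $u_j$ in $B_1$ with $w_j\le1$, and points $y_j\in B_{1/2}$ with $w_j(y_j)>j\rho(y_j)^\gamma$. Let $\e_j=\rho(y_j)>0$, and let $x_j$ maximize
$$
w_j(x)\Big(\frac{\frac34-|x|}{\rho(x)+\e_j}\Big)^\gamma\quad\text{over }\overline B_{3/4}.
$$
The maximum is at least $8^{-\gamma}j$. Hence $\rho_j=\rho(x_j)>0$ and $R_j=(\frac34-|x_j|)/(2\rho_j)\to\infty$. We replace $u_j$ by $u_j(x_j+\rho_jx)/(\rho_jw_j(x_j))$. Since $\rho$ is $1$-Lipschitz, the new functions satisfy
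$$
w_j(0)=1,\qquad\rho(0)=1,\qquad w_j(x)\le2^\gamma(1+|x|)^\gamma\ \text{ in }B_{R_j}.
$$
So a subsequence is admissible in $\R^d$ and the origin is strong. By Lemma \ref{lem:strong}, superlevel sets of $u_j$ converge along a further subsequence to a calibrated set $E$ with $0\in\partial E$.

If $E$ is a half-space, then Proposition \ref{prop:flat} gives $\rho(0)\ge2$ for large $j$, which is false. By (M2), this finishes the proof for $d\le7$.

Let $d\ge8$. As $\rho(0)=1$, each $u_j$ is increasing in $B_{1/2}$ along all directions in a cone of fixed opening. So $E$ is a Lipschitz epigraph near $0$, and $0$ is a regular point. By Lemma \ref{lem:jac}, $W=1/\overline w$ is a Jacobi supersolution. It satisfies $W(0)\le1$ and $W\ge2^{-\gamma}(1+|x|)^{-\gamma}$. This contradicts Lemma \ref{lem:decay}.
\end{proof}

\begin{proof}[Proof of ii) and iii)]
Now $p$ is fixed. Suppose that $\partial_eu>w/2$ in $B_r(x)$. Then $v=(\partial_eu)^\theta$ solves the uniformly elliptic equation
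$$\Div\big((w/\partial_eu)^{\theta-1}a\nabla v\big)=0 .$$
By Harnack's inequality, $w$ is comparable to $w(x)$ in $B_{r/2}(x)$. The $C^{1,\alpha}$ estimate and Schauder theory then give
\begin{equation}\label{eq:Dk}
|D^iu(x)|\le C(d,p,i)\,w(x)\,\rho(x)^{1-i},\qquad i\ge1 .
\end{equation}
Let $\|u\|_{L^\infty(B_2)}\le1$. By Lemma \ref{lem:grad} and i), we get $|D^iu|\le C\rho^{1+\gamma-i}$ at the noncritical points of $B_{1/2}$. Write $1+\gamma=k+\alpha$. Since $\rho$ is at most the distance to the critical set, induction shows that the derivatives of orders $1,\dots,k$ exist and vanish on that set. To obtain $|D^ku(x)-D^ku(y)|\le C|x-y|^\alpha$, we use the bound for $D^{k+1}u$ if $|x-y|<\frac12\max\{\rho(x),\rho(y)\}$, and the bound for $D^ku$ otherwise. This proves ii).

In the situation of iii), applying i) in large balls gives $\rho=\infty$ at every noncritical point. By \eqref{eq:Dk}, $D^2u=0$ at all such points, so $u$ is affine.
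\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mvp}]
Take $1<\gamma<\gamma_d$. At noncritical points, \eqref{eq:mvp} follows from the Taylor expansion in \cite{MPR}. At a critical point $x$ we have $u(y)-u(x)=O(|y-x|^{1+\gamma})$, and \eqref{eq:mvp} is immediate.
\end{proof}

\section{The size of the exceptional set}\label{sec:dim}
\begin{proof}[Proof of Theorem \ref{thm:dim}]
Fix $d-8<t<s$ and put $\kappa=(s-t)/K$. For a ball $B$ let $r(B)$ be its radius and $M(B)=\sup_{2B}w$.

\textit{Step 1.} We claim that there are $\delta>0$ and $p_0>1$ with the following property. If $p<p_0$ and $w\le1$ in $B_2$, then the critical points in $\overline B_1$ are covered by finitely many balls $B$, centered in $\overline B_1$, with
$$
\delta\le r(B)\le\tfrac14,\qquad\sum r(B)^tM(B)^\kappa\le\tfrac12 .
$$
Otherwise there are counterexamples $u_j$ with $\delta_j\to0$ and $p_j\to1$, and we may assume that they form an admissible sequence in $B_2$. Let $S$ be the set of points of $\overline B_1$ that are singular for some calibrated set. It is compact by (M1).

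Consider the connected components of the regular parts of all calibrated boundaries. By Lemma \ref{lem:cross}(a), any two of them are equal or disjoint. Their closures are minimizing boundaries in $B_2$, and distinct ones are disjoint by (M5). The second part of (M5) gives $\dim S\le d-8$. So $S$ is covered by finitely many balls with $\sum r(B)^t\le1/4$.

Let $x\in\overline B_1\setminus S$. If $x$ is strong, then by Lemma \ref{lem:strong} and Corollary \ref{cor:reg} it has a neighborhood which contains no critical point of $u_j$ for large $j$. If $x$ is not strong, it is the center of a small ball with $M(B)\le m^{1/\theta_j}$ for large $j$, where $m<1$. Extracting a finite cover of $\overline B_1$, we see that the property holds for large $j$. This proves the claim.

\textit{Step 2.} Start with a ball whose double is compactly contained in the domain of $u$, and apply Step 1 repeatedly, after rescaling. Balls with $M(B)=0$ are discarded, since $u$ is constant in them. The sum of $r(B)^tM(B)^\kappa$ over the balls of all generations is finite. So the balls with $M(B)>r(B)^K$ satisfy $\sum r(B)^s<\infty$. The points that lie in infinitely many of these balls form an $\mathcal H^s$-null set.

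Let $x$ be any other critical point of the initial ball, near which $u$ is not constant. It lies in a chain of balls whose consecutive radii have ratios in $[\delta,1/4]$, and all but finitely many of them satisfy $M(B)\le r(B)^K$. Hence $w(y)=O(|y-x|^K)$.
\end{proof}

\section{Sharpness}\label{sec:sharp}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write $x=(y,z)\in\R^k\times\R^l$ with $l=\lfloor d/2\rfloor$ and $k=d-l$. Let $|y|=r\cos\phi$ and $|z|=r\sin\phi$. Put
$$
s_*=\frac{l-1}{d-2},\qquad f=\sin^2\phi-s_*,\qquad h=(l-1)\cot\phi-(k-1)\tan\phi=-2(d-2)\frac{f}{f'},
$$
and let $\phi_*$ be the zero of $f$.

\textit{Step 1: An ODE.} We look for a solution with $\nabla u=r^{\alpha-1}\omega(\phi)(\sin\psi\,e_r+\cos\psi\,e_\phi)$, where $\psi=\psi(\phi)$ and $\omega>0$. With $q=d-1+\theta(\alpha-1)$, the conditions that this field is a gradient and that $\Div\sigma=0$ are
\begin{equation}\label{eq:sys}
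\frac{\omega'}{\omega}\sin\psi=(\alpha-\psi')\cos\psi,\qquad\Big(\theta\frac{\omega'}{\omega}+h\Big)\cos\psi=(\psi'-q)\sin\psi .
\end{equation}
They are equivalent to
\begin{equation}\label{eq:ode}
(\sin^2\psi+\theta\cos^2\psi)\,\psi'=\theta\alpha\cos^2\psi+q\sin^2\psi+h\sin\psi\cos\psi
\end{equation}
together with
$$
\frac{\omega'}{\omega}=\frac{\cos\psi\,\big((\alpha-q)\sin\psi-h\cos\psi\big)}{\sin^2\psi+\theta\cos^2\psi}.
$$
After multiplication by $\sin2\phi$, equation \eqref{eq:ode} becomes a smooth planar system with saddles at $(\phi,\psi)=(0,-\pi/2)$ and $(\pi/2,\pi/2)$. Their invariant manifolds give solutions $\psi_-$ and $\psi_+$ on $(0,\pi/2)$, which depend continuously on $\alpha$ and satisfy
$$\psi_-(0)=-\tfrac\pi2,\quad\psi_-'(0)=\tfrac ql,\qquad\psi_+(\tfrac\pi2)=\tfrac\pi2,\quad\psi_+'(\tfrac\pi2)=\tfrac qk .$$
For $\alpha=0$ the zero function solves \eqref{eq:ode}, so $\psi_-<0<\psi_+$.

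\textit{Step 2: A barrier.} Fix $\bar\alpha\in(1+\gamma_d,7/2)$ and $\beta_0\in(1+\gamma_d,\bar\alpha)$. We construct a smooth function $\beta(\phi)>0$ with $\beta(\phi_*)=\beta_0$ such that $\Psi=\arctan(\beta f/f')$ satisfies
\begin{equation}\label{eq:bar}
\Psi'<d-1+h\cot\Psi=d-1-\frac{2(d-2)}{\beta}\quad\text{on }[0,\pi/2].
\end{equation}
The inequality $\beta<d-1-2(d-2)/\beta$ holds exactly when $\beta\in J=(1+\gamma_d,\,d-2-\gamma_d)$, and $\beta_0\in J$. For constant $\beta$,
$$
\Psi'=\beta\,\frac{f'^2+4f^2+(4s_*-2)f}{f'^2+\beta^2f^2}.
$$
If $d$ is even, then $s_*=1/2$, so $\Psi'\le\beta$ for $\beta\geq2$, and $\beta\equiv\beta_0$ works.

If $d\ge9$ is odd, then $|4s_*-2|\le2/7$ and $f'^2+4f^2\ge4s_*^2\ge36/49$. For $\beta\equiv4$ this gives $\Psi'\le4.01<d/2$, which is \eqref{eq:bar}. We modify $\beta$ near $\phi_*$. With $t=\phi-\phi_*$, we have $\Psi'=\beta+t\beta'+O(t)$ as long as $\beta$ and $t\beta'$ are bounded, and $[\beta_0,4]\subset J$. So we can let $\beta$ pass from $\beta_0$ at $t=0$ to $4$ within a short interval, keeping $|t\beta'|$ small, without violating \eqref{eq:bar}.

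\textit{Step 3: Shooting.} Take $\alpha=\bar\alpha$. For $\psi=\Psi$, the right-hand side of \eqref{eq:ode} minus the left-hand side equals
$$
(q+h\cot\Psi-\Psi')\sin^2\Psi+\theta(\bar\alpha-\Psi')\cos^2\Psi .
$$
The first bracket is bounded below by a positive constant. The second is positive near $\phi_*$, where $\Psi'$ is close to $\beta_0$. So the expression is positive on $[0,\pi/2]$ for small $\theta$. At the endpoints, \eqref{eq:bar} gives $\Psi'(0)<q/l$ and $\Psi'(\pi/2)<q/k$. By comparison, $\psi_->\Psi>\psi_+$ on $(0,\pi/2)$.

By Step 1 and continuity, $\psi_-(\phi_*)=\psi_+(\phi_*)$ for some $\alpha\in(0,\bar\alpha)$. Then $\psi=\psi_-=\psi_+$ solves \eqref{eq:ode}, and $\omega'/\omega$ is bounded. The function $u=\alpha^{-1}r^\alpha\omega\sin\psi$ belongs to $W^{1,p}_{\rm loc}(\R^d)$. By \eqref{eq:sys}, $\Div\sigma=0$ outside $\{y=0\}\cup\{z=0\}$. This set has codimension at least $4$ and $|\sigma|\le Cr^{\theta(\alpha-1)}$, so it is removable. Thus $u$ is $p$-harmonic in $\R^d$.

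Since $u$ is even and of class $C^1$, the origin is a critical point. Also, $|\nabla u|$ is comparable to $r^{\alpha-1}$. Letting $\bar\alpha\downarrow1+\gamma_d$ slowly as $p\to1$, and using Theorem \ref{thm:main} for the lower bound, we get $\gamma_{d,p}:=\alpha-1\to\gamma_d$. In particular $2<\alpha<4$ for $p$ near $1$. If $u$ were of class $C^{1+\gamma}$ with $1+\gamma>\alpha$, it would be a homogeneous polynomial of degree $\alpha$. Then $\alpha=3$, which is impossible for an even function.
\end{proof}

\appendix
\section{Auxiliary estimates}
The constants in this appendix depend only on $d$.

\begin{lemma}\label{lem:grad}
If $u$ is $p$-harmonic in $B_r(x)$, then $w(x)\le\dfrac{C}{\sqrt\theta\,r}\osc_{B_r(x)}u$.
\end{lemma}
\begin{proof}
Where $w>0$, \eqref{eq:L} gives $Lw=2(1-\theta)w|b|^2+w|D\nu|_a^2\ge0$ and $L(u-u(x))^2=2\theta w^2$. For a standard cutoff $\phi$ in $B_r(x)$, Young's inequality gives $L(\phi^2w^2)\ge-Cw^2/r^2$. Hence
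$$\phi^2w^2+\frac{C}{\theta r^2}(u-u(x))^2$$
is a strict subsolution of $L$ where $w>0$. Its maximum over the support of $\phi$ is therefore attained where $\phi w=0$.
\end{proof}

\begin{lemma}\label{lem:dg}
There is $c_0>0$ with the following property. If $u$ is $p$-harmonic in $B_r$, $|\sigma|\le2$ and $|\{u>t\}\cap B_r|\le c_0|B_r|$, then $u\le t+2^{-1/\theta}r$ in $B_{r/2}$.
\end{lemma}
\begin{proof}
We may take $r=1$. Put $t_i=t+(1-2^{-i})2^{-1/\theta}$, $r_i=\frac12+2^{-i-1}$ and $Y_i=|\{u>t_i\}\cap B_{r_i}|$. Let $\chi=\min\{1,(u-t_i)_+/(t_{i+1}-t_i)\}$. Distinguishing the cases $|\sigma|\ge1/2$ and $w<2^{-1/\theta}$, we get
$$|\nabla\chi|\le2|\sigma||\nabla\chi|+2^{i+1}1_{\{u>t_i\}}.$$
Let $\phi$ be a cutoff between $B_{r_{i+1}}$ and $B_{r_i}$. By the Sobolev inequality and \eqref{eq:flux},
$$Y_{i+1}^{1-1/d}\le C\int|\nabla(\phi\chi)|\le C2^iY_i .$$
Thus $Y_i\to0$ if $c_0$ is small.
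\end{proof}

\begin{lemma}\label{lem:two}
Let $u$ be $p$-harmonic near $x$ and $y$. Let $G$ be smooth, and let $(x,y)$ be a local maximum point of $G$ on the set of pairs with $u(x)-u(y)\ge\lambda$. Assume that $n_x=-\nabla_xG(x,y)$ and $n_y=\nabla_yG(x,y)$ are nonzero, and put
$$Q(\xi,\eta)=\frac{d^2}{dt^2}G(x+t\xi,y+t\eta)\Big|_{t=0}.$$
Let $(\xi_i)$ and $(\eta_i)$ be orthogonal bases with $|\xi_i|=1/|n_x|$, $|\eta_i|=1/|n_y|$, $\xi_d=n_x/|n_x|^2$ and $\eta_d=n_y/|n_y|^2$. Then
\begin{equation}\label{eq:two}
\sum_{i<d}Q(\xi_i,\eta_i)+\theta\,Q(\xi_d,\eta_d)\le0 .
\end{equation}
If $|n_x|,|n_y|\in[\frac12,3]$, then for given $(\eta_i)$ one can choose $(\xi_i)$ with $|\xi_i-\eta_i|\le C|n_x-n_y|$.
\end{lemma}
\begin{proof}
Locally, the function $u(x)-u(y)$ is less than $\lambda$ wherever $G$ exceeds its value at the given pair. At that pair it therefore equals $\lambda$, and it has a maximum over the closure of this smooth region. So $\nabla u(x)=\mu n_x$ and $\nabla u(y)=\mu n_y$ with $\mu\ge0$. Keeping $y$ fixed, we see that $u<u(x)$ in a ball which has $x$ on its boundary. By Hopf's lemma \cite{Vaz}, $\mu>0$. Hence $u$ is smooth near both points, and
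$$
D^2u(x)\xi\cdot\xi-D^2u(y)\eta\cdot\eta+\mu\,Q(\xi,\eta)\le0\qquad\text{whenever }n_x\cdot\xi=n_y\cdot\eta .
$$
We add these inequalities for the pairs $(\xi_i,\eta_i)$, with weight $\theta$ for $i=d$. The terms with $D^2u$ add up to multiples of $Lu(x)$ and $Lu(y)$, which vanish. For the last claim, use the smallest rotation that takes the direction of $n_y$ to that of $n_x$.
\end{proof}

\end{document}
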